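\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title{The critical growth of primary pseudo-polynomials\\ (Beyond Ruzsa's Conjecture)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An integer sequence $(a_n)_{n\ge0}$ is a primary pseudo-polynomial if $a_{n+p}\equiv a_n \bmod p$ for all $n$ and all primes $p$. Ruzsa's Conjecture concerns those of exponential growth rate less than $e$. We study the critical rate $e$ itself, where the natural scale is the product $P_n$ of the primes up to $n$. We prove that a primary pseudo-polynomial is a polynomial as soon as $a_n=O(P_ne^{-\kappa\sqrt{n\log n}})$ for some $\kappa>1$, whereas uncountably many of them satisfy $|a_n|\le P_n$. We then impose the congruences only for the primes of an arbitrary infinite set, and show that the conclusion holds if $a_n=O(\Pi_n^{1-\varepsilon})$, where $\Pi_n$ is the product of these primes up to $n$. The exponent is optimal, and the case of positive density is a conjecture of Kuperberg. Finally, we show that the optimal constant in the P\'olya type theorem of Delaygue and Rivoal is $\log(4e)$, twice the value they obtained.
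\end{abstract}

\section{Introduction}

The values $a_n=Q(n)$ of a polynomial $Q\in\Z[X]$ satisfy $a_{n+k}\equiv a_n\bmod k$ for all $n\ge0$ and $k\ge1$. Hall \cite{hall} gave the name \emph{pseudo-polynomial} to any integer sequence with this property. We shall need these congruences only for prime moduli, and sometimes only for a few of them. Throughout, $\cP$ is an infinite set of prime numbers.

\begin{defi}
A sequence $a=(a_n)_{n\ge0}$ of integers is a $\cP$-pseudo-polynomial if $a_{n+p}\equiv a_n\bmod p$ for all $n\ge0$ and all $p\in\cP$. When $\cP$ is the set of all primes, $a$ is called a primary pseudo-polynomial, as in \cite{dr}.
\end{defi}

We say that $a$ \emph{is a polynomial} if there is $Q\in\Q[X]$ with $a_n=Q(n)$ for all $n\ge0$. We say that $a$ is \emph{$P$-recursive} if it satisfies a non-zero linear recurrence with coefficients in $\Q[n]$, that is, if $f_a(x):=\sum_{n\ge0} a_nx^n$ is $D$-finite. For real $x\ge0$, we set
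$$
P_x:=\prod_{p\le x}p,\qquad \theta(x):=\log P_x,\qquad
\Pi_x:=\prod_{p\in\cP,\ p\le x}p,\qquad \vartheta(x):=\log \Pi_x .
$$

Let $S$ be the shift, $(Sa)_n=a_{n+1}$, and let $\Delta:=S-1$. The \emph{binomial transform} of $a$ is $b_n:=(\Delta^na)_0$, and $a$ is a polynomial exactly when $b_n$ is eventually zero. Since $\Delta^p\equiv S^p-1\bmod p$, a sequence of integers $a$ is a $\cP$-pseudo-polynomial if and only if
\begin{equation}\label{eq:hall}
\Pi_n\mid b_n\quad\text{for all } n\ge0 ;
\end{equation}
see Delaygue and Rivoal \cite[Theorem 1 and \S3]{dr}.

Once $a_0,\dots,a_{n-1}$ are chosen, the congruences $a_n\equiv a_{n-p}\bmod p$, for $p\in\cP$ and $p\le n$, prescribe the class of $a_n$ modulo $\Pi_n$ and nothing more. This class meets $[-\Pi_n,\Pi_n]$ at least twice. Hence
\begin{equation}\label{eq:many}
\text{uncountably many $\cP$-pseudo-polynomials satisfy $|a_n|\le\Pi_n$ for all $n$,}
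\end{equation}
and only countably many of them are polynomials. This construction goes back to Hall \cite{hall}; see also \cite[Theorem 1$(iv)$]{dr}. As $P_n^{1/n}\to e$, it explains the constant in the following conjecture, which Ruzsa \cite{ruzsa} stated for pseudo-polynomials.

\begin{conj}\label{conj:ruzsa}
A primary pseudo-polynomial with $\limsup_n|a_n|^{1/n}<e$ is a polynomial.
\end{conj}

Hall and Ruzsa obtained the bound $e-1$ in place of $e$. Perelli and Zannier \cite{pz} reached $e^{0.66}$, and showed that the hypothesis of Conjecture \ref{conj:ruzsa} makes $a$ $P$-recursive. Zannier \cite{zannier} reached $e^{0.75}$ by means of the arithmetic theory of differential equations; this is the best published bound that we know. Delaygue \cite{delaygue} recently treated the case where $f_a$ has at most two singular directions. Kuperberg \cite{kup} proposed an extension to sets of primes of positive density.

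\begin{conj}[Kuperberg]\label{conj:kup}
Assume that $\vartheta(x)\sim\alpha x$ with $\alpha>0$. A $\cP$-pseudo-polynomial with $\limsup_n|a_n|^{1/n}<e^{\alpha}$ is a polynomial.
\end{conj}

She proved it with $e^{\beta\alpha}$ in place of $e^\alpha$, where $\beta\approx0.715$.

Both conjectures follow from the results below. They only involve the exponential growth rate, however. They say nothing about sequences of growth $e^{n+o(n)}$, which is where the transition to \eqref{eq:many} takes place, nor about sets $\cP$ of density zero. These two situations are our main subject. We state three theorems, followed by a proposition used in all three proofs.

\medskip

\noindent{\bf{\em $\bullet$ Primary pseudo-polynomials of growth rate $e$.}}
Our main result locates the transition, on the logarithmic scale, up to an error $O(\sqrt{n\log n})$.

\begin{theo}\label{theo:1}
Let $a$ be a primary pseudo-polynomial. Assume that, for some $\kappa>1$,
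\begin{equation}\label{eq:critical}
a_n=O\Big(P_n\,e^{-\kappa\sqrt{n\log n}}\Big).
\end{equation}
Then $a$ is a polynomial.
\end{theo}

By \eqref{eq:many}, the conclusion fails for $\kappa=0$. By the Prime Number Theorem with its classical error term, \eqref{eq:critical} holds if
$$
a_n=O\big(e^{\,n-n/(\log n)^B}\big)
$$
for some $B>0$, however large. Under the Riemann Hypothesis, it holds if $a_n=O(e^{\,n-C\sqrt n\log^2n})$ for a suitable absolute constant $C$. Since $d_n:=\mathrm{lcm}\{1,\dots,n\}=P_ne^{O(\sqrt n)}$, one may replace $P_n$ by $d_n$ in the theorem. This is the natural scale for Hall's pseudo-polynomials.

We have not closed the gap between \eqref{eq:critical} and \eqref{eq:many}. We expect that $a_n=o(P_n)$ is enough, but we cannot prove it.

\medskip

\noindent{\bf{\em $\bullet$ Arbitrary sets of primes.}}
The next result makes no assumption on the density or the regularity of $\cP$.

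\begin{theo}\label{theo:2}
Let $\cP$ be any infinite set of primes, and let $a$ be a $\cP$-pseudo-polynomial. If $a_n=O(\Pi_n^{1-\varepsilon})$ for some $\varepsilon>0$, then $a$ is a polynomial.
\end{theo}

By \eqref{eq:many}, there is no $\cP$ for which one can take $\varepsilon=0$. Conjecture \ref{conj:kup} is the case $\vartheta(x)\sim\alpha x$. The theorem also covers lacunary sets, and sets in which dense blocks of primes alternate with arbitrarily long gaps.

\medskip

\noindent{\bf{\em $\bullet$ The optimal P\'olya type result.}}
We set $\varphi_a(z):=\sum_{n\ge0}a_nz^{-n-1}$, and we write $\capa(E)$ for the logarithmic capacity of a compact set $E\subset\C$.

\begin{theo}\label{theo:3}
Let $E\subset\C$ be compact, with connected complement. Consider the primary pseudo-polynomials $a$ such that $\varphi_a$ converges near $\infty$ and extends analytically to $\C\setminus E$.
\begin{itemize}
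\item[$(i)$] If $\capa(E)<e$, all of them are polynomials.
\item[$(ii)$] If $\capa(E)>e$ and $E$ is symmetric about the real axis, there are uncountably many of them.
\end{itemize}
\end{theo}

Capacity was used in this problem by Delaygue \cite{delaygue}, whose estimates for Hankel determinants give $(i)$ with $\sqrt e$ in place of $e$. The case of a segment has the following consequence.

\begin{coro}\label{coro:1}
Let $a$ be a primary pseudo-polynomial. Let $F$ be analytic in a half-plane $\Re(x)>u$, with $F(n)=a_n$ for all large $n$. Assume that, in this half-plane,
$$
|F(x)|\le c\,(1+|x|)^m e^{\rho\Re(x)}
$$
for some $c,m\ge0$ and $0<\rho<\log(4e)$. Then $a$ is a polynomial and $F\in\Q[x]$. This is false for every $\rho>\log(4e)$, even with $m=0$.
\end{coro}

Delaygue and Rivoal \cite[Theorem 4]{dr} obtained the first assertion for $m=0$ and $\rho<\log(2\sqrt e)\approx1.193$. Here $\log(4e)\approx2.386$. We do not decide the boundary cases $\capa(E)=e$ and $\rho=\log(4e)$.

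\medskip

\noindent{\bf{\em $\bullet$ From linear recurrences to polynomials.}}
Except when $\cP$ has very sparse stretches, we first prove that $a$ is $P$-recursive. As in \cite{pz}, we use the auxiliary sequences $q(n)a_{n+j}$, with $q$ a polynomial. We replace the box principle by an interpolation determinant taken at the successive orders of vanishing. This is a standard device of transcendence theory, used for instance in the holonomy bounds of \cite{cdt}. We then conclude with the following result.

\begin{prop}\label{prop:1}
Let $a$ be a $P$-recursive $\cP$-pseudo-polynomial with $\limsup_n|a_n|^{1/n}<\infty$. Then $a$ is a polynomial in each of the following cases:
\begin{itemize}
\item[$(i)$] $\sum_{p\in\cP}1/p=+\infty$;
\item[$(ii)$] $\liminf_{N\to+\infty}\big(\max_{n\le N}|a_n|\big)^{1/N}\le1$.
\end{itemize}
\end{prop}

The case where $f_a$ is algebraic is treated in \cite{zannier} and \cite[Theorem 2]{dr}.

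\medskip

Theorems \ref{theo:1} and \ref{theo:2} are proved in \S\ref{sec:1} and \S\ref{sec:2}, and Theorem \ref{theo:3} and its corollary in \S\ref{sec:3}. The proof of Proposition \ref{prop:1}, in \S\ref{sec:4}, is independent of these sections.

\section{Proof of Theorem \ref{theo:1}}\label{sec:1}

\subsection{A determinant}

The $\cP$-pseudo-polynomials form a ring under termwise operations, which contains $\Z[n]$ and is stable under $S$. If one of them, say $g$, vanishes at $0,\dots,n-1$, then $\Pi_n$ divides $g(n)$.

Suppose that we are given, for each $n\ge0$, a monic polynomial $T_n\in\C[z]$ of degree $n$. For a sequence $g$, we set
$$
g^*(n):=\big(T_n(S)g\big)(0).
$$
Until \S\ref{sec:3} we take $T_n=z^n$, so that $g^*=g$.

\begin{lem}\label{lem:det}
Let $g_1,\dots,g_K$ be $\cP$-pseudo-polynomials, linearly independent over $\Q$. There are integers $0\le n_1<\dots<n_K$ such that, for every $i\le K$, the matrix $(g_l^*(n_h))_{l\le K,\,h\le i}$ has an $i\times i$ minor of modulus at least $\Pi_{n_1}\cdots\Pi_{n_i}$.
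\end{lem}

\begin{proof}
The group generated by the $g_l$ has a basis $e_1,\dots,e_K$ in echelon form: the first non-zero term of $e_l$ has index $n_l$, and $n_1<\dots<n_K$. We have $e_l^*(n)=0$ for $n<n_l$, and $e_l^*(n_l)=e_l(n_l)$ is a non-zero multiple of $\Pi_{n_l}$.

Write $g_l=\sum_s U_{l,s}e_s$ with $U\in \mathrm{GL}_K(\Z)$. The matrix of the lemma is the product of the first $i$ columns of $U$ by the triangular matrix $(e_s^*(n_h))_{s,h\le i}$. The first factor has a non-zero integer $i\times i$ minor. The determinant of the second is a non-zero multiple of $\Pi_{n_1}\cdots\Pi_{n_i}$.
\end{proof}

\subsection{The auxiliary sequences}

Set $\omega(n):=\sqrt{n\log n}$ and $\omega(0):=0$. Let $c\ge1$ be such that $|a_n|\le cP_ne^{-\kappa\omega(n)}$ for all $n\ge0$. By Proposition \ref{prop:1}$(i)$, it is enough to prove that $a$ is $P$-recursive. Assume that it is not. Then the sequences
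$$
g_{j,k}(n):=P_k\binom nk a_{n+j}\qquad(j,k\ge0)
$$
are linearly independent. They are primary pseudo-polynomials, because $n\mapsto P_k\binom nk$ is one by \eqref{eq:hall}. Since $\omega$ is non-decreasing,
\begin{equation}\label{eq:gjk}
|g_{j,k}(n)|\le cP_n\,e^{\lambda_{j,k}(n)-\kappa\omega(n)},\qquad
\lambda_{j,k}(n):=\theta(n+j)-\theta(n)+\log^+\Big(P_k\binom nk\Big).
\end{equation}

Let $X$ be a parameter tending to $+\infty$. We set
$$
\ell:=\log X,\qquad L:=\sqrt{X\ell},\qquad u_{j,k}:=j+\frac{k\ell}2,\qquad I:=\{(j,k)\in\mathbb N^2: u_{j,k}\le L\}.
$$
The set $I$ consists of the lattice points of a right triangle whose legs $L$ and $2L/\ell$ both tend to infinity. Hence
\begin{equation}\label{eq:count}
K:=\#I\sim X,\qquad \sum_{(j,k)\in I}u_{j,k}\sim\frac23LX .
\end{equation}

\begin{lem}\label{lem:cost}
Uniformly for $(j,k)\in I$, we have
$$
\lambda_{j,k}(n)\le u_{j,k}+o(1)\big(L+\omega(n)\big)
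$$
for all $n\ge0$ outside a set of $O(X/\ell^2)$ integers which does not depend on $(j,k)$. On that set, $\lambda_{j,k}(n)=O(L\ell)$. The terms $o(1)$ and $O(\cdot)$ are uniform in $n$.
\end{lem}

\begin{proof}
Assume first that $n>X\ell^3$. Since $P_k\le4^k$, we have
$$
\lambda_{j,k}(n)\le j\log(2n)+k\log(4n)=O(L\log n).
$$
This is enough, because $L\log(n)/\omega(n)=\sqrt{X\ell\log(n)/n}=O(\ell^{-1/2})$.

Assume now that $n\le X\ell^3$. For $1\le k\le k_0:=2L/\ell$, the bound $\binom nk\le(en/k)^k$ gives
$$
\log^+\Big(P_k\binom nk\Big)\le\frac{k\ell}2+k\log\frac{4e\ell^3\sqrt X}{k}
\le\frac{k\ell}2+k_0\log(2e\ell^{7/2})=\frac{k\ell}2+o(L),
$$
where we used that $k\log(4e\ell^3\sqrt X/k)$ increases on $[1,k_0]$. For $k=0$ the left-hand side is zero. Moreover $\theta(n+j)-\theta(n)=O(L\ell)$ trivially.

Put $h_0:=\lceil L/\ell\rceil=o(L)$. Call $n\le X\ell^3$ \emph{exceptional} if $\theta(n+j)-\theta(n)>j+2h_0$ for some integer $j\in[0,L]$. It remains to show that there are $O(X/\ell^2)$ exceptional integers. We use the Prime Number Theorem in almost all short intervals, which follows from Huxley's zero density estimate; see \cite[\S6]{sv}. For every $B>0$, uniformly for integers $Y\ge2$ and $Y^{1/4}\le h\le Y$,
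\begin{equation}\label{eq:sv}
\sum_{Y\le n<2Y}\big(\theta(n+h)-\theta(n)-h\big)^2\ll_B \frac{h^2Y}{(\log Y)^{B}}.
\end{equation}
If $n$ is exceptional, then $\theta(n+h)-\theta(n)-h>h_0$ for one of the $O(\ell)$ positive multiples $h\le L+h_0$ of $h_0$. For each such $h$ we have $(h/h_0)^2=O(\ell^2)$. We apply \eqref{eq:sv} with $B=8$, letting $Y$ run through the powers of $2$ in $[X^{2/3},X\ell^3]$. The number of exceptional integers is thus
$$
\ll X^{2/3}+\ell\cdot\ell^2\cdot X\ell^3\cdot\ell^{-8}\ll X/\ell^2 ,
$$
as required.
\end{proof}

\subsection{Conclusion of the proof}

We apply Lemma \ref{lem:det}, with $i=K$, to the $g_{j,k}$ with $(j,k)\in I$. The determinant of $(g_{j,k}(n_h))$ has modulus at least $P_{n_1}\cdots P_{n_K}$. Each of the $K!$ terms of its expansion involves every pair $(j,k)$ once and every $n_h$ once. We bound these terms by \eqref{eq:gjk} and Lemma \ref{lem:cost}. The factors $P_{n_h}$ cancel, and we are left with
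$$
\big(\kappa-o(1)\big)\sum_{h=1}^K\omega(n_h)\le\sum_{(j,k)\in I}u_{j,k}+o(LK)+O(LX/\ell)+K\log(cK).
$$
By \eqref{eq:count}, the right-hand side is $(\frac23+o(1))LX$. On the other hand $n_h\ge h-1$, so that
$$
\sum_{h=1}^K\omega(n_h)\ge\sum_{n<K}\omega(n)\sim\frac23K\sqrt{K\log K}\sim\frac23LX .
$$
Letting $X\to+\infty$ gives $\kappa\le1$, a contradiction. This proves Theorem \ref{theo:1}.

\section{Proof of Theorem \ref{theo:2}}\label{sec:2}

We may assume that $0<\varepsilon<1$ and that $|a_n|\le c\,\Pi_n^{1-\varepsilon}$ for all $n\ge0$, with $c\ge1$. The argument depends on whether the inequality
\begin{equation}\label{eq:flat}
\vartheta\big(X\vartheta(X)\big)\le\Big(1+\frac\varepsilon2\Big)\vartheta(X)
\end{equation}
has arbitrarily large solutions $X$.

\subsection{The case where \eqref{eq:flat} has arbitrarily large solutions}

Let $X$ tend to infinity through solutions of \eqref{eq:flat}, and put $t:=\vartheta(X)$. Then
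\begin{equation}\label{eq:flatbound}
|a_n|\le c\,e^{(1-\varepsilon/2)t}\qquad(0\le n\le Xt).
\end{equation}
Let $k$ be the number of elements of $\cP\cap[1,X]$, and let $Y:=\min(X,e^{\varepsilon t/4})$, which tends to infinity with $X$. We call a prime of $\cP\cap[1,X]$ \emph{small} if it is at most $Y$, and \emph{large} otherwise. There are at most $4/\varepsilon$ large primes. There are $o(\vartheta(Y))$ small ones, because a product of $m$ distinct primes is at least $m!$. Hence
\begin{equation}\label{eq:k}
k=o(\vartheta(Y)),\quad\text{and in particular}\quad k=o(t).
\end{equation}
We shall prove that $b_n=0$ for all $n\ge k$, provided $X$ is large enough.

For a small prime $q$, set
$$
F_q(z):=\prod_{p\in\cP,\ p\le X,\ p\ne q}(z^p-1).
$$
All the terms of $F_q(S)a$ are divisible by $\Pi_X/q$, which is at least $e^{(1-\varepsilon/4)t}$. Those of index $n\le2X$ involve only the $a_m$ with $m\le(k+2)X\le Xt$. By \eqref{eq:flatbound}, their modulus is at most $2^kc\,e^{(1-\varepsilon/2)t}$. By \eqref{eq:k}, they are therefore zero.

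Let $\Phi_p(z):=(z^p-1)/(z-1)$ and
$$
F(z):=(z-1)^{k-1}\prod_{p\text{ large}}\Phi_p(z),\qquad\text{so that}\qquad F_q=F\prod_{p\text{ small},\ p\neq q}\Phi_p .
$$
The $\Phi_p$ are pairwise coprime. The partial fraction expansion of $1/\prod_{p\text{ small}}\Phi_p$ thus provides polynomials $W_q\in\Q[z]$ of degree less than $X$ such that $F=\sum_{q\text{ small}}W_qF_q$. It follows that $F(S)a$ vanishes at all $n\le X$.

Let $q$ be small. As $F(S)a$ has period $q$ modulo $q$, it is identically zero modulo $q$. So is $\Delta^qa$. For a large prime $p$ we have $\Phi_p(1)=p\not\equiv0\bmod q$. Hence $(z-1)^{k-1}$ lies in the ideal of $\mathbb F_q[z]$ generated by $F$ and $(z-1)^q$, and $\Delta^{k-1}a\equiv0\bmod q$. Thus $q\mid b_n$ for all $n\ge k$. Together with \eqref{eq:hall}, this gives
$$
\Pi_{\max(n,Y)}\mid b_n\qquad(n\ge k).
$$

Suppose that $b_n\ne0$ for some $n\ge k$, and take $n$ minimal. Then
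$$
(\Delta^ka)_{n-k}=\sum_{i=0}^{n-k}\binom{n-k}ib_{k+i}=b_n .
$$
With $M:=\max(n,Y)$, we obtain $\Pi_M\le|b_n|\le2^kc\,\Pi_M^{1-\varepsilon}$. Hence $\varepsilon\vartheta(Y)\le k\log2+\log c$, which contradicts \eqref{eq:k} for large $X$. So $a$ is a polynomial.

\subsection{The case where \eqref{eq:flat} fails for all large $X$}

Choose $X_0$ such that $\vartheta(X_0)\ge2$ and \eqref{eq:flat} fails for all $X\ge X_0$. Define $X_{i+1}:=X_i\vartheta(X_i)$, so that $\vartheta(X_i)\ge2(1+\varepsilon/2)^i$. If $X_i\le x<X_{i+1}$, then $i=O(\log\vartheta(x))$ and
$$
\log x\le\log X_0+(i+1)\log\vartheta(x)=O\big((\log\vartheta(x))^2\big).
$$
In particular,
\begin{equation}\label{eq:log4}
\vartheta(x)\ge(\log x)^4\quad\text{for all large }x.
\end{equation}

We claim that $a$ is $P$-recursive. Assume that it is not. Let $R$ be a large integer, $D:=\lfloor(\log R)^2\rfloor$ and $K:=RD$. The $K$ sequences $n^ka_{n+j}$, with $0\le j<R$ and $0\le k<D$, are linearly independent $\cP$-pseudo-polynomials. If $R$ is large enough, \eqref{eq:log4} shows that for all $n\ge0$,
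$$
K\,|n^ka_{n+j}|\le cK(n+R)^De^{(1-\varepsilon)\vartheta(n+R)}\le e^{(1-\varepsilon/2)\vartheta(n+R)} .
$$
Let $n_1<\dots<n_K$ be given by Lemma \ref{lem:det}. Set $t_h:=\vartheta(n_h+R)$ and $s_i:=t_1+\dots+t_i$. Since $i!\le K^i$, the lemma gives $\sum_{h\le i}\vartheta(n_h)\le(1-\varepsilon/2)s_i$, that is,
\begin{equation}\label{eq:prefix}
\frac\varepsilon2s_i\le\sum_{h=1}^i\big(\vartheta(n_h+R)-\vartheta(n_h)\big)\qquad(1\le i\le K).
\end{equation}

We bound the right-hand side in two ways. First, a prime belongs to at most $R$ of the intervals $(n_h,n_h+R]$, so the sum is at most $Rt_i$. As $t_i=s_i-s_{i-1}$, we get $s_{i-1}\le(1-\frac{\varepsilon}{2R})s_i$ for $2\le i\le K$. Since $s_1\ge1$, it follows that
\begin{equation}\label{eq:slow}
s_K\ge e^{\varepsilon(K-1)/(2R)}\ge e^{\varepsilon(D-1)/2}.
\end{equation}
Secondly, the $h$-th term of the sum is at most $R\log(n_h+R)\le R\sqrt{t_h}$, by \eqref{eq:log4}. With $i=K$ in \eqref{eq:prefix}, the Cauchy--Schwarz inequality gives $\frac\varepsilon2s_K\le R\sqrt{Ks_K}$. Hence $s_K\le4R^3D/\varepsilon^2$. For large $R$ this contradicts \eqref{eq:slow}, and the claim is proved.

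Finally, $|a_n|\le c\,\Pi_n\le c\,4^n$. If $\liminf_x\vartheta(x)/x>0$, then $\sum_{p\in\cP}1/p$ diverges by partial summation, and Proposition \ref{prop:1}$(i)$ applies. Otherwise Proposition \ref{prop:1}$(ii)$ applies. This proves Theorem \ref{theo:2}.

\section{Proof of Theorem \ref{theo:3} and Corollary \ref{coro:1}}\label{sec:3}

We refer to \cite{ransford} for the standard facts of potential theory used below.

\subsection{Proof of Theorem \ref{theo:3}}

$(i)$ Fix $\tau$ with $\capa(E)<\tau<e$. The capacity of $E$ equals its Chebyshev constant, so there is a monic polynomial $Q$, of some degree $m\ge1$, with $|Q|<\tau^m$ on $E$. After increasing $\tau$ slightly, the lemniscate $\Gamma:=\{|Q|=\tau^m\}$ is smooth. We orient it as the boundary of $\{|Q|<\tau^m\}$. For $n=hm+s$ with $0\le s<m$, we take $T_n:=z^sQ^h$. Then $T_n=O(\tau^n)$ on $\Gamma$.

By Proposition \ref{prop:1}$(i)$, it suffices to show that $a$ is $P$-recursive. Assume that it is not. Set $g_k(n):=n^ka_n$ and $g_{j,k}:=S^jg_k$. The $g_{j,k}$ are linearly independent primary pseudo-polynomials. Since $\varphi_{g_{k+1}}=-(z\varphi_{g_k})'$, every $\varphi_{g_k}$ is analytic outside $E$, and Cauchy's formula gives
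$$
g_{j,k}^*(n)=\frac1{2i\pi}\int_\Gamma T_n(z)z^j\varphi_{g_k}(z)\,dz .
$$
Let $B:=\max(1,\max_\Gamma|z|)$. For $j<R$ and $k<D$, we deduce that $|g_{j,k}^*(n)|\le C_DB^R\tau^n$, where $C_D$ depends neither on $R$ nor on $n$. Lemma \ref{lem:det}, with $i=K=RD$, yields
$$
\sum_{h=1}^K\big(\theta(n_h)-n_h\log\tau\big)\le K\log(KC_DB^R).
$$
By the Prime Number Theorem, there are $\eta>0$ and $C'$ such that $\theta(n)-n\log\tau\ge2\eta n-C'$ for all $n$. As $n_h\ge h-1$, we obtain
$$
\eta(RD-1)-C'\le\log(RDC_D)+R\log B .
$$
We fix $D>\log(B)/\eta$ and let $R\to+\infty$ to get a contradiction.

\medskip

$(ii)$ Let $\nu$ be the equilibrium measure of $E$, and let now $T_n$ be the monic orthogonal polynomials in $L^2(\nu)$. Their coefficients are real, since $\nu$ is invariant under complex conjugation. By Frostman's theorem, $\int\log|z-w|\,d\nu(z)\ge\log\capa(E)$ for every $w\in\C$. Jensen's inequality then gives
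$$
\|T_n\|_{2}\ge\exp\int\log|T_n|\,d\nu\ge\capa(E)^n .
$$

The real number $a^*(n)-a_n$ depends only on $a_0,\dots,a_{n-1}$. The construction leading to \eqref{eq:many} therefore provides uncountably many primary pseudo-polynomials with $|a^*(n)|\le P_n$ for all $n$. For each of them, the orthogonal series
$$
\psi:=\sum_{n\ge0}a^*(n)\frac{\overline{T_n}}{\|T_n\|_2^2}
$$
converges in $L^2(\nu)$, because $\capa(E)>e$. We have $\int T_n\psi\,d\nu=a^*(n)$ for all $n$. By linearity,
\begin{equation}\label{eq:moment}
a_n=\int w^n\psi(w)\,d\nu(w)\qquad(n\ge0).
\end{equation}
Hence $\varphi_a(z)=\int\psi(w)(z-w)^{-1}d\nu(w)$ near $\infty$, and this integral is analytic outside $E$.

\subsection{Proof of Corollary \ref{coro:1}}

Choose an integer $N>\max(u,0)+1$ such that $F(n)=a_n$ for $n\ge N$. For $0<w<e^{-\rho}$, moving the line of integration to the right gives Lindel\"of's representation
$$
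\sum_{n\ge N}a_n(-w)^n=\frac i2\int_{N-1/2-i\infty}^{N-1/2+i\infty}\frac{F(s)w^s}{\sin(\pi s)}\,ds .
$$
As $F$ has polynomial growth on vertical lines, the integral is analytic for $|\arg w|<\pi$. Moreover $f_a$ converges for $|x|<e^{-\rho}$. So $f_a$ extends to $\C\setminus[e^{-\rho},+\infty)$, and $\varphi_a(z)=f_a(1/z)/z$ extends to $\C\setminus[0,e^\rho]$. The segment $[0,e^\rho]$ has capacity $e^\rho/4<e$. By Theorem \ref{theo:3}$(i)$, $a_n=Q(n)$ for some $Q\in\Q[X]$.

For a large integer $m'$, the function $(F(x)-Q(x))e^{-\rho x}(x-u+1)^{-m'}$ is analytic and bounded in $\Re(x)>u$. It vanishes at all large integers, which do not satisfy the Blaschke condition. Hence $F=Q$.

If $\rho>\log(4e)$, the proof of Theorem \ref{theo:3}$(ii)$ with $E=[0,e^\rho]$ gives a non-polynomial primary pseudo-polynomial of the form \eqref{eq:moment}. The function $F(x):=\int w^x\psi(w)\,d\nu(w)$ is analytic in $\Re(x)>0$. It satisfies $|F(x)|\le\|\psi\|_1e^{\rho\Re(x)}$ there, and $F(n)=a_n$ for $n\ge1$.

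\section{Proof of Proposition \ref{prop:1}}\label{sec:4}

\subsection{The recurrence of a $G$-function}

A series $\sum c_nx^n\in\Q[[x]]$ is a $G$-function if it is $D$-finite, and if both $|c_n|$ and the common denominator of $c_0,\dots,c_n$ grow at most exponentially. We use the following results of Andr\'e, Chudnovsky and Katz; see \cite[\S3]{andre}.
\begin{itemize}
\item A non-zero differential operator of minimal order annihilating a $G$-function is a $G$-operator.
\item A product of $G$-operators is a $G$-operator.
\item A $G$-operator is Fuchsian with rational exponents, and its solutions in $\Q[[x]]$ are $G$-functions.
\end{itemize}
The next lemma is essentially contained in Fischler and Rivoal \cite[\S4]{fr}.

\begin{lem}\label{lem:rec}
Let $\sum c_nx^n\in\Q[[x]]$ be a $G$-function which is not a polynomial. There exist integers $r,\mu\ge1$, $n_0\ge0$ and polynomials $q_0,\dots,q_r\in\Z[z]$ of degree at most $\mu$ with the following properties.
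\begin{itemize}
\item[$(a)$] Both $q_0$ and $q_r$ have degree $\mu$, and all their roots are negative rational numbers.
\item[$(b)$] The sequence $u_n=c_{n+n_0}$ satisfies $\sum_{i=0}^rq_i(n)u_{n+i}=0$ for all $n\ge0$.
\item[$(c)$] For every rational solution $(u_n)_{n\ge0}$ of this recurrence, the common denominator of $u_0,\dots,u_N$ is $e^{O(N)}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal L$ be a minimal operator for the series, and let $\mu$ be its order. The points $0$ and $\infty$ are at worst regular singularities. Hence, up to a rational factor on the left,
$$
\mathcal L=\sum_{j=0}^rx^jQ_j\Big(x\frac d{dx}\Big),\qquad Q_j\in\Z[z],\quad \deg Q_j\le\mu=\deg Q_0=\deg Q_r ,
$$
where $Q_0(z)$ and $Q_r(-z)$ are the indicial polynomials at $0$ and $\infty$ \cite[Lemma 1]{fr}. Their roots are rational. Set $q_i(z):=Q_{r-i}(z+n_0+i)$ with $n_0$ large. Then $(a)$ and $(b)$ hold, and $r\ge1$ because the series is not a polynomial.

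In $(c)$, the series $\mathcal L\big(\sum u_nx^{n+n_0}\big)$ is a polynomial of degree less than $n_0+r$. So $\sum u_nx^{n+n_0}$ is annihilated by the $G$-operator $(d/dx)^{n_0+r}\mathcal L$, and is a $G$-function.
\end{proof}

With $V_n:={}^t(c_{n+n_0},\dots,c_{n+n_0+r-1})$, the recurrence reads $V_{n+1}=A(n)V_n$. Here $A(z)$ is a companion matrix, $q_rA$ has entries in $\Z[z]$, and $\det A=\pm q_0/q_r$. We set
$$
Y(n):=A(n-1)\cdots A(0),\qquad Y(0):=I_r .
$$
Then $V_n=Y(n)V_0$, and $V_0\ne0$ because the series is not a polynomial. Let $\delta_N$ be the common denominator of the entries of $Y(0),\dots,Y(N)$. By $(c)$,
\begin{equation}\label{eq:den}
\log\delta_N=O(N).
\end{equation}

\subsection{Proof of $(i)$}

The series $f_b(x)=\frac1{1+x}f_a\big(\frac x{1+x}\big)$ is $D$-finite, with integer coefficients and a positive radius of convergence. It is therefore a $G$-function. We assume that it is not a polynomial, and apply the above with $c_n=b_n$. We shall prove that $\sum_{p\in\cP}1/p$ converges.

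Write the roots of $q_0q_r$ as $-\gamma$. Let $d\ge1$ be a common denominator of the $\gamma$'s, and set $C:=d(r\mu+3)$.

\begin{lem}\label{lem:padic}
For every large enough $p\in\cP$ and every integer $k$ with $1\le k\le p/C$, we have $v_p(\delta_{Ckp})\ge k/r$.
\end{lem}

\begin{proof}
We take $p$ larger than $d$ and all the $\gamma$'s, not dividing the leading coefficients of $q_0$ and $q_r$, and such that $V_0\not\equiv0\bmod p$. By \eqref{eq:hall},
\begin{equation}\label{eq:Vp}
Y(pj)V_0=V_{pj}\equiv0\bmod p\qquad(j\ge1).
\end{equation}
Let $v$ be the Gauss valuation on $\Q(t)$; on a polynomial, it is the least $p$-adic valuation of a coefficient. Let $\mathcal O$ be its valuation ring. The automorphism $\sigma:t\mapsto t+1$ preserves $\mathcal O$.

\smallskip
\noindent\emph{Step 1: products over a period.}
For each $\gamma$, exactly one $j\in\{0,\dots,p-1\}$ satisfies $v_p(\gamma+j)>0$. For this $j$ we have $\gamma+j=p\gamma'$, with $d\gamma'\in\Z$ and $0<\gamma'<2$. Thus, for $q\in\{q_0,q_r\}$,
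$$
\prod_{j=0}^{p-1}q(pt+j)=p^\mu U(t)\prod_{\gamma}(t+\gamma').
$$
Here $-\gamma$ runs through the roots of $q$ with multiplicity, and $U\in\Z_{(p)}[t]$ reduces modulo $p$ to a non-zero constant. This product has Gauss valuation $\mu$. Its value at an integer $t\in[0,p/d-2]$ also has valuation $\mu$, since $0<d(t+\gamma')<p$.

Set $B_i(t):=\prod_{0\le j<pi}q_r(pt+j)$. For integers $m,i\ge0$ with $m+i\le p/d-1$, we deduce that
\begin{equation}\label{eq:units}
v(B_i)=v_p(B_i(m))=\mu i\qquad\text{and}\qquad v_p(\det Y(pm))=0 .
\end{equation}

\smallskip
\noindent\emph{Step 2: a chain of lattices.}
Set $M_i(t):=A(pt+pi-1)\cdots A(pt+1)A(pt)$ and $M_0:=I_r$. Then
$$
M_{i+1}=\sigma(M_i)M_1\qquad\text{and}\qquad Y(p(m+i))=M_i(m)Y(pm).
$$
Let $\Lambda_i\subset\Q(t)^r$ be the $\mathcal O$-module spanned by the rows of $M_0,\dots,M_i$. (This saturation process is analogous to the one of G\'erard and Levelt \cite{gl} for differential systems.) The $\Lambda_i$ increase, and $\Lambda_{i+1}=\mathcal O^r+\sigma(\Lambda_i)M_1$. Hence the chain is constant as soon as two consecutive terms agree.

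Let $w_i\ge0$ be the length of $\Lambda_i/\mathcal O^r$. Then $-w_i$ is the least Gauss valuation of a determinant formed from $r$ rows of $M_0,\dots,M_i$.

For $m+i\le p/d-1$, let $-w_i(m)$ be the least $p$-adic valuation of these determinants at $t=m$. By \eqref{eq:units}, it is also the valuation of the determinant of a basis of the $\Z_{(p)}$-lattice
$$
\Omega_{m,i}:=\text{the span of the rows of } Y(pm),\,Y(p(m+1)),\dots,Y(p(m+i)).
$$

\smallskip
\noindent\emph{Step 3: specialization.}
Each of the determinants of Step 2 has the form $H(t)/B_i(t)^r$ with $H\in\Z[pt]$. Since $v_p(H(m))\ge v(H)$, \eqref{eq:units} gives
\begin{equation}\label{eq:spec}
w_i(m)\le w_i\qquad(m+i\le p/d-1).
\end{equation}
Now take $i=k$, and choose a determinant of Gauss valuation $-w_k$. Then $v(H)=r\mu k-w_k\le r\mu k$. The coefficient of $t^s$ in $H$ is divisible by $p^s$. Hence the reduction of $p^{-v(H)}H$ modulo $p$ is a non-zero polynomial of degree at most $r\mu k$. The hypothesis $Ck\le p$ gives
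$$
(r\mu+1)k+1\le p/d-1 .
$$
In particular $1,\dots,r\mu k+1$ are distinct modulo $p$, and one of them, say $m$, is not a root of this reduction. For this $m$ we have
\begin{equation}\label{eq:goodm}
m\ge1,\qquad m+k\le\min(Ck,\ p/d-1),\qquad w_k(m)=w_k .
\end{equation}

\smallskip
\noindent\emph{Step 4: the chain does not stop.}
Suppose that $w_k<k$. Then two consecutive terms among $\Lambda_0,\dots,\Lambda_k$ agree, so $w_{m+k}=w_k$. By \eqref{eq:spec} and \eqref{eq:goodm},
$$
w_{m+k}(0)\le w_{m+k}=w_k(m).
$$
But $\Omega_{m,k}\subset\Omega_{0,m+k}$, and the quotient has length $w_{m+k}(0)-w_k(m)$. The two lattices are therefore equal. So the rows of $Y(0)=I_r$ are $\Z_{(p)}$-linear combinations of rows of matrices $Y(pj)$ with $j\ge1$. By \eqref{eq:Vp}, this forces $V_0\equiv0\bmod p$, contrary to the choice of $p$.

Hence $w_k(m)=w_k\ge k$. Thus some determinant formed from $r$ rows of matrices $Y(n)$, with $n\le Ckp$, has valuation at most $-k$. One of its entries has valuation at most $-k/r$, which proves the lemma.
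\end{proof}

Let $N$ be large. For $p\in\cP$ with $\sqrt N<p\le N$, the integer $k:=\lfloor N/(Cp)\rfloor$ is at most $p/C$. Lemma \ref{lem:padic} gives $rv_p(\delta_N)\ge k$, which is trivial if $k=0$. Therefore
$$
r\log\delta_N\ge\frac NC\sum_{p\in\cP,\ \sqrt N<p\le N}\frac{\log p}p-\theta(N).
$$
By \eqref{eq:den}, the sum on the right is bounded independently of $N$. It follows that
$$
\sum_{p\in\cP,\ \sqrt N<p\le N}\frac1p=O\Big(\frac1{\log N}\Big).
$$
Summing over $N=2^{2^i}$ shows that $\sum_{p\in\cP}1/p$ converges. This proves $(i)$.

\subsection{Proof of $(ii)$}

We first show that $f_a$ is rational. We may assume that it is not a polynomial, and apply Lemma \ref{lem:rec} with $c_n=a_n$. Since $\deg q_i\le\deg q_r$ for all $i$, the matrix $A(n)$ has a limit as $n\to+\infty$. A Perron type theorem \cite{pituk} states that, for any solution of such a system $V_{n+1}=A(n)V_n$ which is not eventually zero, $\|V_n\|^{1/n}$ converges. By the hypothesis of $(ii)$, the limit is at most $1$. So $f_a$ converges in the open unit disc.

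By the P\'olya--Carlson Theorem \cite{carlson}, a series in $\Z[[x]]$ which converges in that disc is either rational or has the unit circle as a natural boundary. A $D$-finite series has no natural boundary. Hence $f_a$ is rational, and so is $f_b$.

Write $f_b=U/W$ with $U,W\in\Z[x]$ coprime in $\Q[x]$. For large $p\in\cP$, the reductions of $U$ and $W$ modulo $p$ are coprime, and that of $W$ has degree $\deg W$. By \eqref{eq:hall}, the reduction of $f_b$ is a polynomial. So $W$ is constant, $b_n$ is eventually zero, and $a$ is a polynomial. This completes the proof of Proposition \ref{prop:1}.

\noindent Keywords: Primary pseudo-polynomial, Ruzsa's Conjecture, $G$-functions, Linear recurrences, Logarithmic capacity.

\medskip

\noindent MSC 2020: 11B50 (Primary); 11B37, 11N05, 30C85 (Secondary).

\end{document}
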